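\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Non-uniqueness for ideal MHD]{Sharp non-uniqueness for the Cauchy problem of the three-dimensional ideal incompressible magnetohydrodynamics equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

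\begin{abstract}
By results of Zhang and Giardi, the ideal incompressible MHD system on $\R^3$ with a nonzero constant initial magnetic field has a unique local solution when the initial velocity lies in $H^s$, $s>2$. We prove that uniqueness fails for every $s<2$. For such $s$, there is an arbitrarily small, compactly supported initial velocity that generates a continuum of global solutions in $C([0,\infty);H^s)$. There is no external force. The solutions conserve energy, are carried by bi-Lipschitz flows, and can be taken H\"older continuous with any prescribed exponent below one. Thus the exponent $2$ is the uniqueness threshold in both Lagrangian and Eulerian coordinates, although it lies half a derivative above scaling.
\end{abstract}
\maketitle

\section{Introduction}
We consider a perfectly conducting incompressible fluid whose magnetic field is initially uniform. After a rotation and a rescaling, the velocity $v$, the magnetic field $b$ and the total pressure $q$ satisfy
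\begin{equation}\label{MHD}
\begin{cases}
\partial_tv+v\cdot\nabla v-b\cdot\nabla b+\nabla q=0,\qquad (t,x)\in\R^+\times\R^3,\\
\partial_tb+v\cdot\nabla b-b\cdot\nabla v=0,\\
\dv v=\dv b=0,\qquad (v,b)|_{t=0}=(v_0,e_1).
\end{cases}
\end{equation}
If $X(t,y)$ is the flow of $v$, then $v\circ X=\partial_tX$ and $b\circ X=\partial_1X$. With $\Box=\partial_t^2-\partial_1^2$, the system becomes
\begin{equation}\label{Lag}
\Box X=-(\nabla q)\circ X,\qquad \det\nabla X=1,\qquad (X,\partial_tX)|_{t=0}=(y,v_0).
\end{equation}
We ask how much Sobolev regularity is needed for $v_0$ to determine the solution.

\subsection{Previous results}
In dimension $n$, the energy method gives local well-posedness in $H^s$ for $s>\frac n2+1$ \cite{Sch,Sec}. For the Euler equations this is optimal \cite{BL}; see \cite{WYY} for ill-posedness results for MHD. A background field improves the situation, because the two families of Alfv\'en waves separate. Bardos, Sulem and Sulem \cite{BSS} used this to obtain global solutions for small, localized, regular data.

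Zhang \cite{Z} found a null form in the equation for $\nabla X$. For constant initial magnetic field and $2\le n\le4$, this gave well-posedness in Lagrangian coordinates for $s>\frac{n+1}2$. Giardi \cite{G} proved the Eulerian counterpart in all dimensions, including uniqueness among all distributional solutions with $(v,b-e_1)\in C_tH^s$. In $\R^3$, both results require $s>2$.

Convex integration produces rough solutions of ideal MHD that do not conserve energy \cite{FLS,GS}. A second route to non-uniqueness is instability. It was proposed by Jia and \v Sver\'ak \cite{JS} and carried out, with an external force, by Vishik \cite{V} and by Albritton, Bru\`e and Colombo \cite{ABC}. For the planar Euler equations with $L^p$ vorticity, the force was recently removed by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{H1,H2}; the paper \cite{H1} uses arrays of vortices. These are the closest precedents of our result. Planar Euler flows do solve \eqref{MHD} with $b\equiv e_1$. However, they have infinite energy in $\R^3$ and do not feel the magnetic field, and an $L^p$ bound on the vorticity does not control $H^s$ for $s>1$.

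\subsection{Motivation}
Zhang's theorem is presented in \cite{Z} as a step toward the sharp regularity for \eqref{MHD}. The scaling exponent is $\frac32$, so one might hope that the null structure gives uniqueness for $\frac32<s\le2$. We show that it does not when $s<2$.

Consider a vortex tube of radius $\ell$ and length $\tau\gg\ell$, parallel to $e_1$, with angular velocity of size $A/\tau$. Its $H^s$ norm is about $A\tau^{-1/2}\ell^{2-s}$, which is small for thin tubes exactly when $s<2$. For a time of order $\tau$, the tube is Kelvin--Helmholtz unstable and amplifies disturbances by a factor $e^{cA}$. It then splits into Alfv\'en waves, and the amplification stops. We nest infinitely many such tubes, so that each amplifies the disturbance left by the next smaller one. A disturbance can then emerge from scale zero at time zero. Since the magnetic field switches off each instability, the solution keeps its regularity.

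\subsection{Statement of the result}
As in \cite{Z}, $H^{a,b}$ denotes the space with norm $\|\langle\xi\rangle^a\langle\xi_1\rangle^b\hat f\|_{L^2}$.

\begin{theorem}\label{thm}
Let $1\le s<2$, $3<p<\infty$ and $\varepsilon>0$. There are a compactly supported divergence-free field $v_0$, smooth away from the origin, and a family $(v^\theta,b^\theta)$, $|\theta|\le\theta_0$, of global distributional solutions of \eqref{MHD}, where $\theta_0>0$, with the following properties.
\begin{enumerate}
\item $(v^\theta,b^\theta-e_1)\in C([0,\infty);H^s\cap W^{1,p}(\R^3))$, with norm at most $\varepsilon$ at all times. Energy and cross helicity are conserved.
\item Each solution has a volume-preserving flow $X^\theta$ that is bi-Lipschitz uniformly in time, solves \eqref{Lag}, and satisfies
\[
\nabla X^\theta-I\in C([0,\infty);H^{s-1,1})\cap C^1([0,\infty);H^{s-1,0}).
\]
\item No two of these solutions agree on an interval $[0,T]$ with $T>0$.
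\end{enumerate}
\end{theorem}

\begin{remark}
The solutions lie in the Eulerian class of \cite{G} and in the Lagrangian class of \cite{Z}. Hence, in $\R^3$, neither uniqueness theorem extends to any $s<2$. The solutions also belong to $C^{1-3/p}$, far above the Onsager exponent. We do not treat the endpoint $s=2$ or other dimensions.
\end{remark}

\begin{remark}
Several tools are borrowed. The null structure comes from \cite{Z}, and the use of a div--curl system for the force from \cite{G}. The $L^1$ norms in null directions are those of one-dimensional wave maps \cite{KT}. Discrete rotational symmetry in scale-invariant spaces follows Elgindi and Jeong \cite{EJ}. Lemma \ref{ghost} uses Alinhac's ghost weight \cite{A}. The linearization in terms of the displacement goes back to Frieman and Rotenberg \cite{FR}. As in \cite{CFMS}, we obtain an unstable vortex by smoothing a piecewise constant profile.
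\end{remark}

\subsection{Notations}
We write $x'=(0,x_2,x_3)$, $r=|x'|$ and $Jx=e_1\times x$, and $\vartheta$ is the polar angle of $x'$. The Leray projection is $\PP$. We set $\partial_\pm=\partial_t\pm\partial_1$. Inverses such as $\partial_\pm^{-1}$ and $\Box^{-1}$ are taken with zero data at $t=0$.

A vector field has \emph{mode $n$} if its cylindrical components are proportional to $e^{in\vartheta}$, and likewise for scalars. Its Cartesian components then have angular frequencies $n$ and $n\pm1$. From now on $n$ denotes a mode. A field is \emph{$m$-symmetric} if it contains only modes in $m\mathbb Z$.

Fix $\delta\in(0,\frac14)$ with $s<2-\frac\delta2$ and $p<\frac2\delta$. The construction has the following parameters, chosen in this order:
\begin{enumerate}
\item a real profile $\Omega\in C_c^\infty((1,2))$ and an integer $m\ge100$;
\item a smooth $\alpha\ge0$ supported in $[-2,-1]\cup[1,2]$, and $\Lambda$ with $\Lambda^\delta>4$;
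\item a large integer $j_0$.
\end{enumerate}
Constants $C$ depend only on $\delta,\Omega,m$. Constants in $\lesssim$ may also depend on $s,p,\alpha,\Lambda$, and on the mode when one is fixed, but never on $j_0$ or on $j\ge j_0$. The symbol $o(1)$ refers to $j_0\to\infty$, uniformly in $j\ge j_0$.

\subsection{Organization of the paper}
Section \ref{der} reduces \eqref{Lag} to a polynomial equation. Section \ref{pre} introduces the spaces and states the main linear result, Proposition \ref{lin}. Section \ref{null} contains the null form estimates, and Section \ref{pf} proves Theorem \ref{thm}. Proposition \ref{lin} is proved in Section \ref{app}.

\section{Derivation of the equations around a twisted flow}\label{der}
For $j\ge j_0$, let $\ell_j=\Lambda^{-j}$, $\tau_j=4^{-j}$ and $T_j=\{\ell_j<r<2\ell_j\}$. Note that $\ell_j^\delta/\tau_j=o(1)$. Put
\[
\alpha_j=\tau_j^{-1}\alpha(\cdot/\tau_j),\quad \alpha_j^\pm=\alpha_j(x_1\pm t),\quad \Omega_j=\Omega(r/\ell_j),\quad a_j=\Omega_jJx,
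\]
and let $\Psi_j(r)$ satisfy $\nabla\Psi_j=\Omega_j^2x'$. The initial velocity is
\[
v_0=\sum_{j\ge j_0}\alpha_j(x_1)\,a_j .
\]
As an approximate flow we take
\[
\bar X(t,y)=e^{\Theta J}y,\qquad \Theta=\frac12\sum_j\Omega_j\int_{y_1-t}^{y_1+t}\alpha_j .
\]
This map preserves volume, $y_1$ and $r$. It is uniformly bi-Lipschitz, and its initial data are $(y,v_0)$. Set $u^\pm=\sum_j\alpha_j^\pm a_j$ and $D_\pm=\partial_\pm+u^\pm\cdot\nabla$. Then
\[
\partial_\pm(F\circ\bar X)=(D_\pm F)\circ\bar X,\qquad
\Box\bar X=\bar\Gamma\circ\bar X,\qquad \bar\Gamma=-\sum_j\alpha_j^+\alpha_j^-\nabla\Psi_j .
\]

Our unknown is a pair $h=(\omega,\rho)$, where $\omega$ is a divergence-free vector field and $\rho$ is a scalar. Define
\[
G=\cH h:=\nabla\Delta^{-1}\rho-\curl\Delta^{-1}\omega,\qquad \xi=(D_+D_-)^{-1}G,
\]
\[
\Phi=x+\xi,\qquad \Gamma=\bar\Gamma+G,\qquad X=\Phi\circ\bar X=\bar X+\Box^{-1}(G\circ\bar X).
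\]
Thus $(\curl G,\dv G)=h$ and $\Box X=\Gamma\circ\bar X$, and $X$ has initial data $(y,v_0)$ for every $h$. We shall obtain \eqref{Lag} by solving
\begin{equation}\label{F}
\mathcal F(h):=\Big(\curl\sum_i\Gamma^i\nabla\Phi^i,\ D_+D_-\det\nabla\Phi\Big)=0 .
\end{equation}

\begin{lemma}\label{exp}
We have
\[
\mathcal F(h)=(\curl\bar\Gamma,0)+\mathcal Lh+E'h+\mathcal N(h),\qquad \mathcal L=I-E\cH,\quad E=\sum_jE_j,
\]
where $\mathcal N$ consists of quadratic and cubic terms, and
\begin{align*}
E_jG&=\big(-\curl(\alpha_j^+\alpha_j^-\nabla^2\Psi_j\,\xi),\ 1_{T_j}[\dv,D_+D_-]\xi\big),\\
E'h&=\sum_j\big(\curl(\partial_1(\alpha_j^+\alpha_j^-)(\xi\cdot\nabla\Psi_j)e_1),\ 0\big).
\end{align*}
The pair $E_jG$ is supported in $\supp\Omega_j$ and depends only on $G|_{T_j}$.
\end{lemma}
\begin{proof}
The linear part of \eqref{F} is $\big(\curl(G-\sum_i\xi^i\nabla\bar\Gamma^i),\,D_+D_-\dv\xi\big)$. Inserting $\bar\Gamma$ gives the expansion. Since $\partial_\mp u^\pm=0$,
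\begin{equation}\label{comm}
[\dv,D_+D_-]\xi=\operatorname{tr}\big(\nabla u^+\nabla D_-\xi+\nabla u^-\nabla D_+\xi+((u^+\!\cdot\nabla)\nabla u^--\nabla u^+\nabla u^-)\nabla\xi\big).
\end{equation}
The last assertion follows from this formula and from $D_\pm r=0$.
\end{proof}

\section{Preliminaries}\label{pre}
Let $Q=\{|x_1|<1,\ 1<r<2\}$ and $F_{R,z}(t,x)=F(t,ze_1+Rx)$. We call $ze_1+RQ$ a \emph{cell}. Define
\begin{gather*}
[F]_R(t,z)=\|F_{R,z}\|_{H^3(Q)}+\min(R,1)^\delta\|(\partial_1F)_{R,z}\|_{H^2(Q)},\\
\|F\|_R=\int_0^\infty\!\!\int_\R[F]_R\,dz\,dt,\qquad \|F\|_Y=\sup_{R>0}\,\langle R\rangle^{7/4}\|F\|_R .
\end{gather*}
Let $\mathcal Y$ be the Banach space of $m$-symmetric pairs $(\omega,\rho)\in Y$ with $\dv\omega=0$. For $R\le1$ we also use the weaker norms
\[
|f|_R=R^{-1}\int_0^\infty\!\!\int_\R\|f_{R,z}\|_{L^2(Q)}\,dz\,dt,\qquad |f|_R^*=|f|_R+R^\delta|\partial_1f|_R .
\]
We have
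\begin{equation}\label{alg}
[FF']_R\le C[F]_R[F']_R,\qquad [F\circ\bar X^{\pm1}]_R\lesssim[F]_R .
\end{equation}
The first bound is the algebra property of Sobolev spaces. For the second, $\bar X$ preserves each cell and has bounded derivatives after rescaling. Moreover $\partial_1(F\circ\bar X)=(\partial_1F+\partial_1\Theta\,\partial_\vartheta F)\circ\bar X$, and $\partial_1\Theta$ and its rescaled derivatives are $\lesssim\tau_j^{-1}\le\ell_j^{-\delta}$ on $T_j$.

\begin{lemma}\label{far}
Let $F$ be a scalar supported in $\{R'\le r\le2R'\}$, and let $\psi=\Delta^{-1}F$. Suppose that either $\|F\|_{R'}\le1$, or $F=\dv f$ with $f$ supported in the same set and $|f|^*_{R'}\le1$.
\begin{enumerate}
\item If $R\ge16R'$, then $\|\nabla^2\psi\|_R\le C(R'/R)^{2-\delta}$.
\item If $R\le R'/16$ and $F$ does not contain the angular frequencies $\pm2$, then $\|\nabla^2\psi\|_R\le C(R/R')^\delta+C\min(R',1)^{1-\delta}$.
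\item In both ranges, if $F$ has a single angular frequency $k$ with $|k|\ge3$, then $\|\nabla^2\psi\|_R\le(C\min(R/R',R'/R))^{|k|-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S=\max(R,R')$. Between the two shells, the derivatives of order $d$ of the Newton kernel are $O((S+|x_1-y_1|)^{-1-d})$. Integrating in $x_1$ gives (1).

In the range of (2), the same bound gives, for $1\le d\le6$,
\[
\iint\sup_{|x-ze_1|\le R'/2}\big(|\nabla^d\psi|+\min(R',1)^\delta|\nabla^d\partial_1\psi|\big)\,dz\,dt\le CR'^{\,2-d}.
\]
This proves (2) if $R'\ge1$. Let $R'\le1$. The $\partial_1$ part of the norm is at most $C(R/R')^\delta$, and the remaining part differs from the value on the axis by at most $CR/R'$. On the axis, the traceless part of $\nabla_{x'}^2\psi$ vanishes by hypothesis, and its trace is $-\partial_1^2\psi$. Hence $|\nabla^2\psi|\le C|\nabla\partial_1\psi|$ there, which contributes $CR'^{\,1-\delta}$.

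For (3), the kernel extends holomorphically, with the same bounds, when the transverse variable of the inner point ranges over a complex ball of radius $S/C$. Taylor terms of degree less than $|k|$ in this variable do not contribute. Cauchy's estimates give the claim.
\end{proof}

Put $k_R(z)=R^{-1}\langle z/R\rangle^{-3}$. If $h$ is supported where $r/R$ lies in a fixed compact subset of $(1,2)$, then
\begin{equation}\label{loc}
[\nabla\cH h]_{R''}\le C\,k_R*_z[h]_R,\qquad R/16\le R''\le16R .
\end{equation}
To see this, cut $h$ into pieces of length $R$ in $x_1$. Use the Sobolev boundedness of the Riesz transforms for nearby pieces and the kernel bound for the others.

\begin{lemma}\label{CZ}
For $h\in\mathcal Y$,
\[
\|\nabla\cH h\|_Y+\|\nabla\cH h\|_{L^1_tL^{6/5}}+\|\cH h\|_{L^1_tL^2}\le C\|h\|_Y .
\]
\end{lemma}
\begin{proof}
No Cartesian component of $h$ contains the frequencies $\pm2$. Decompose $h$ by a geometric partition of unity in $r$, and sum \eqref{loc} and Lemma \ref{far}. This gives the first bound, since $\frac74<2-\delta$. On $\{R<r<2R\}$, the $L^1_tL^{6/5}$ norm of $h$ is at most $CR^{3/2}\|h\|_R$, and this is summable over dyadic $R$. The other two bounds follow from the Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities.
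\end{proof}

We call a bounded operator \emph{$M$-underdetermined} if it has a nontrivial kernel and a right inverse of norm at most $M$. We use two elementary facts.
\begin{itemize}
\item[(U1)] If $L$ is $M$-underdetermined and $\|S\|\le1/(2M)$, then $L+S$ is $2M$-underdetermined.
\item[(U2)] If $I-TS$ is $M$-underdetermined, then $I-ST$ is $(1+M\|S\|\|T\|)$-underdetermined.
\end{itemize}
Indeed, let $\mathcal R$ be the given right inverse and let $e\ne0$ lie in the kernel, so that $e\notin\operatorname{ran}\mathcal R$. For (U1), take $\mathcal R'=\mathcal R(I+S\mathcal R)^{-1}$ and $e-\mathcal R'Se$. For (U2), take $I+S\mathcal RT$ and $Se$.

\begin{proposition}\label{lin}
There are $\Omega,m,\alpha,\Lambda$ and $M$ such that the following hold for all large $j_0$.
\begin{enumerate}
\item The operator $\mathcal L$ is $M$-underdetermined on $\mathcal Y$.
\item For each $t_0>0$ there is an interval $\mathcal I=[t_0,t_1]$, $t_1>t_0$, such that $\|1_{\mathcal I}h\|_Y\le M\|1_{\mathcal I}\mathcal Lh\|_Y$ whenever $h\in\mathcal Y$ vanishes for $t<t_0$.
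\end{enumerate}
\end{proposition}

\section{Bilinear estimates of null forms}\label{null}
Let $\|F\|_{Y_0}=\sup_{R,t,z}[F]_R$. Let $\|F\|_{Y_\pm}$ be the infimum of $\sup_R\langle R\rangle^{7/4}\|\varphi_R\|_{L^1(\R)}$ over all families $(\varphi_R)$ with $[F]_R(t,z)\le\varphi_R(z\pm t)$. We also set
\[
\beta_j=\tau_j^{-1}1_{[-3\tau_j,3\tau_j]},\quad \beta_j^\pm=\beta_j(z\pm t),\quad
\mathcal G_j=\beta_j^+\partial_+^{-1}+\beta_j^-\partial_-^{-1}+\beta_j^+\beta_j^-\Box^{-1}.
\]
Here $\mathcal G_j$ is a positive operator on functions of $(t,z)$.

\begin{lemma}\label{bil}
The map $\mathcal F$ is a polynomial from $\mathcal Y$ to $\mathcal Y$ whose multilinear terms have norm $\lesssim1$. Moreover, $\|\mathcal F(0)\|_Y+\|E'\|=o(1)$, and for $m$-symmetric $G$,
\begin{equation}\label{Ej}
[E_jG]_{\ell_j}\lesssim\mathcal G_j[\nabla G]_{\ell_j}.
\end{equation}
\end{lemma}
\begin{proof}
Integration along characteristics and over backward triangles gives
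\begin{equation}\label{wave}
\|\partial_\mp^{-1}F\|_{Y_\pm}+\|\Box^{-1}F\|_{Y_0}\le2\|F\|_Y .
\end{equation}
By \eqref{alg} and the change of variables $(t,z)\mapsto(z+t,z-t)$,
\begin{equation}\label{nf}
\|FF'\|_Y\le C\|F\|_{Y_+}\|F'\|_{Y_-},\qquad \|FF'\|_Y\le C\|F\|_{Y_0}\|F'\|_Y .
\end{equation}
Each shell $\{R<r<2R\}$ meets at most one $T_j$. On such a shell, $[\partial_\pm\nabla\bar X]_R\lesssim\beta_j^\pm$ and $[\Box\nabla\bar X]_R\lesssim\beta_j^+\beta_j^-$. By Lemma \ref{CZ}, \eqref{alg} and \eqref{wave}, the quantities
\[
\nabla X,\ \nabla\Phi\in Y_0,\qquad \partial_\pm\nabla X\in Y_\pm,\qquad \Box\nabla X,\ \nabla\Gamma\in Y
\]
are therefore bounded affine functions of $h$.

The first component of $\mathcal F$ is $\sum_i\nabla\Gamma^i\times\nabla\Phi^i$. The second, composed with $\bar X$, is $\Box\det\nabla X$. This is a sum of products of the forms $(\Box\nabla X)(\nabla X)(\nabla X)$ and $(\partial_+\nabla X)(\partial_-\nabla X)(\nabla X)$. So \eqref{nf} proves the first assertion.

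By symmetry, the transverse part $\xi'$ of $\xi$ has mean zero on circles about the axis, so $[\xi']_R\le CR[\nabla\xi]_R$. It follows that $E'h$ and $\curl\bar\Gamma$ each gain a factor $\ell_j/\tau_j$ on $T_j$. Together with \eqref{comm}, it also gives, at scale $\ell_j$,
\[
[E_jG]\lesssim\beta_j^+[\nabla D_-\xi]+\beta_j^-[\nabla D_+\xi]+\beta_j^+\beta_j^-[\nabla\xi].
\]
Composing with $\bar X$ shows that $[\nabla D_\mp\xi]\lesssim\partial_\pm^{-1}[\nabla G]$ and $[\nabla\xi]\lesssim\Box^{-1}[\nabla G]$. This proves \eqref{Ej}.
\end{proof}

\begin{lemma}\label{ghost}
Let $K>0$. For all sufficiently large $j$ and all $k\ge0$, the $k$-th power of the map $u\mapsto K\mathcal G_j(k_{\ell_j}*u)$ has norm at most $C(K)2^{-k}$ on $L^1(\R^+\times\R)$.
\end{lemma}
\begin{proof}
Let $W=\exp(-\kappa\int_{z-t}^{z+t}\beta_j)$. Then $e^{-6\kappa}\le W\le1$ and $\partial_\pm W=-2\kappa\beta_j^\pm W$. Integration by parts shows that $\beta_j^\pm\partial_\pm^{-1}$ has norm at most $1/(2\kappa)$ on $L^1(W)$. The third term of $\mathcal G_j$ is the product of these two operators. Also,
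\[
W(t,z)/W(t,z')\le\min\big(e^{2\kappa|z-z'|/\tau_j},e^{6\kappa}\big).
\]
Since $\ell_j/\tau_j\to0$, convolution with $k_{\ell_j}$ has norm at most $2\|k_1\|_{L^1}$ on $L^1(W)$ for large $j$. We choose first $\kappa$ and then $j$ large.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{pf}
\textbf{Step 1: a curve of zeros of $\mathcal F$.}
By Proposition \ref{lin}, Lemma \ref{bil} and (U1), the operator $\mathcal L+E'$ has a right inverse $\mathcal R$ with $\|\mathcal R\|\le2M$, and a kernel element $e$ of norm one. For $h=\theta e+\mathcal Rk$, equation \eqref{F} reads
\[
k=-\mathcal F(0)-\mathcal N(\theta e+\mathcal Rk).
\]
Choose $\theta_0$ small, independently of $j_0$. Then choose $j_0$ so large that $\|\mathcal F(0)\|_Y\le\theta_0/2$. For $|\theta|\le\theta_0$, the right side is a contraction of the ball $\|k\|_Y\le\theta_0$. We obtain zeros $h^\theta$ of $\mathcal F$ with $\|h^\theta\|_Y\lesssim\theta_0$. They are distinct because $e\notin\operatorname{ran}\mathcal R$.

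\textbf{Step 2: return to \eqref{MHD}.}
For small $\theta_0$ we have $\|\nabla\xi\|_{L^\infty}\le\frac12$, so $\Phi$ and $X$ are uniformly bi-Lipschitz. By \eqref{F}, $\Box\det\nabla X=0$. The initial data of $\det\nabla X$ are $(1,\dv v_0)=(1,0)$, and hence $\det\nabla X=1$. Also, $(\nabla\Phi)^{\mathrm T}\Gamma\in L^1_tL^2$ is curl-free, so it equals $-\nabla(q\circ\Phi)$ for some $q$. This is \eqref{Lag}.

Define $Z^\pm=v\pm b$ by $Z^\pm\circ X=\partial_\pm X$. Let $\varphi$ be a test function. The identity $\iint\partial_\pm(\varphi\circ X)=0$ gives $\dv Z^\pm=0$. Testing \eqref{Lag} with $\varphi\circ X$ gives
\begin{equation}\label{Els}
\partial_tZ^\pm+Z^\mp\cdot\nabla Z^\pm+\nabla q=0,
\end{equation}
which is equivalent to the equations in \eqref{MHD}. Since $G\in L^1_tL^2$, the data $(v_0,e_1)$ are attained in $L^2$, and $\|Z^\pm\mp e_1\|_{L^\infty_tL^2}\lesssim\theta_0+o(1)$.

\textbf{Step 3: regularity.}
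Fix $t$ and let $F=(\nabla Z^\pm)\circ X=(\partial_\pm\nabla X)(\nabla X)^{-1}$. The matrix $(\nabla X)^{-1}$ is a polynomial in $\nabla X$, so the proof of Lemma \ref{bil} gives
\[
\int[F]_R\,dz\lesssim c_R:=1_{R\le2\ell_{j_0}}+\theta_0\langle R\rangle^{-7/4}.
\]
It follows that $\sup_z\|F_{R,z}\|_{H^2}\lesssim c_R\min(R^{-\delta},R^{-1})$. For $R\le1$, this comes from integrating $\partial_zF_{R,z}=(\partial_1F)_{R,z}$. For $R\ge1$, it comes from covering a cell by its neighbours. Let $\chi_R$ be a smooth cutoff to $r\approx R$, and let $0\le\gamma\le1$, $2\le p'<\infty$. Then
\[
\|\chi_RF\|_{H^\gamma}\lesssim c_R\,R^{1-\gamma-\delta/2},\qquad \|\chi_RF\|_{L^{p'}}\lesssim c_R\,R^{2/p'-\delta}\qquad(R\le1),
\]
and both norms are $\lesssim\theta_0R^{-5/4}$ for $R\ge1$. We sum over a geometric partition of unity. The result is that $F$ is $\lesssim\theta_0+o(1)$ in $H^\gamma\cap L^{p'}$, for some $\gamma\in(s-1,1)$ and $p'>p$. The same holds for $\partial_\pm\nabla X$.

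Volume-preserving bi-Lipschitz maps preserve these spaces, so $\nabla Z^\pm$ obeys the same bound. By \eqref{Els}, $Z^\pm\mp e_1$ is then Lipschitz in time with values in $L^2$, and its $L^2$ norm is constant. Interpolation gives part (1), once $\theta_0$ is small and $j_0$ is large. Likewise, $\partial_\pm X\mp e_1\in C_tL^2$ implies $\partial_\pm\nabla X\in C_tH^{s-1}$, which gives part (2).

\textbf{Step 4: immediate branching.}
Suppose that the solutions for $\theta\ne\theta'$ agree on $[0,T]$. By symmetry, both flows preserve the axis $r=0$. Since they are bi-Lipschitz, every other trajectory stays away from the axis. By Step 3, $|\nabla v|\lesssim r^{-\delta}$. Hence the two flows agree on $[0,T]$, and $d=h^\theta-h^{\theta'}$ vanishes there.

Let $t_0\in[T,\infty)$ be maximal such that $d=0$ for $t<t_0$, and take $\mathcal I$ from Proposition \ref{lin}(2). The values of $\mathcal F(h)$ up to a given time depend only on the values of $h$ up to that time. Therefore
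\[
\|1_{\mathcal I}d\|_Y\le M\big\|1_{\mathcal I}\big(E'd+\mathcal N(h^\theta)-\mathcal N(h^{\theta'})\big)\big\|_Y\lesssim(o(1)+\theta_0)\|1_{\mathcal I}d\|_Y .
\]
So $d=0$ on $\mathcal I$, which contradicts the choice of $t_0$. \qed

\section{Appendix: The proof of Proposition \ref{lin}}\label{app}
We work with complex fields. Taking real and imaginary parts at the end gives the real statement.

\subsection{The estimates for the planar problem}
Let $a=\Omega Jx$ and $\nabla\Psi=\Omega^2x'$. On fields of mode $n$, the operators $a\cdot\nabla$ and $(a\cdot\nabla)^2+\nabla^2\Psi$ are multiplication by the matrices
\[
B=\Omega(in+J),\qquad N=-n^2\Omega^2+2in\Omega^2J+r(\Omega^2)'e_r\otimes e_r .
\]
Note that $B$ is skew-Hermitian. Let $\mathsf H_n$ be the mode $n$ subspace of $L^2(\R^2_{x'};\C^3)$. Let $\PP_0$ be the orthogonal projection onto its divergence-free subspace $\mathsf H_n^0$. For large $|\sigma_\pm|$, set $\sigma=(\sigma_+,\sigma_-)$ and
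\[
\mathsf v=(\sigma_+^{-1}+\sigma_-^{-1})B+(\sigma_+\sigma_-)^{-1}N,\qquad
\mathsf S(\sigma)=\mathsf v(I+\PP_0\mathsf v)^{-1}=\sum_{k+l\ge1}c_{kl}(\PP_0)\,\sigma_+^{-k}\sigma_-^{-l}.
\]
Each $c_{kl}(\PP_0)$ is a noncommutative polynomial in $B,N,\PP_0$. For $U=(U_+,U_-)\in[0,\infty)^2$, write $|U|=U_++U_-$ and define
\begin{equation}\label{M}
\cM_n(U)=\sum_{k,l\ge1}c_{kl}(\PP_0)\frac{U_+^{k-1}U_-^{l-1}}{(k-1)!\,(l-1)!}
=\frac1{(2\pi i)^2}\oint\!\!\oint e^{\sigma\cdot U}\mathsf S(\sigma)\,d\sigma .
\end{equation}

For $n\ge2$ and $\re\sigma_\pm>0$, consider the equation
\begin{equation}\label{ode}
(r^3wy')'=(n^2-1)rwy,\qquad w=(\sigma_++in\Omega)(\sigma_-+in\Omega).
\end{equation}
The solution equal to $r^{-n-1}$ for $r\ge2$ has the form $\mathsf d_n(\sigma)r^{-n-1}+cr^{n-1}$ for $r\le1$, with $\mathsf d_n$ holomorphic. Let $\lambda_n$ be the supremum of $\min(\re\sigma_+,\re\sigma_-)$ over the zeros of $\mathsf d_n$, with $\lambda_n=0$ if there are none. Put $\lambda_{-n}=\lambda_n$ and $\lambda_0=0$.

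\begin{lemma}\label{pl}
There is $\lambda_*=\lambda_*(\Omega)$ with $\lambda_n<\lambda_*$ for all $n$. If $\kappa>\lambda_n$, then
\[
\|\cM_n(U)\|\le C(n,\kappa)e^{\kappa|U|},\qquad\text{and in addition}\quad \|\cM_n(U)\|\le C\langle n\rangle^Ce^{\lambda_*|U|}.
\]
\end{lemma}
\begin{proof}
By conjugation we may assume $n\ge0$. Let $\mathsf A=\sigma_+\sigma_-(I+\PP_0\mathsf v)$. It acts as $\sigma_+\sigma_-$ on $\mathsf H_n/\mathsf H_n^0$, so it suffices to invert it on $\mathsf H_n^0$.

The Lie derivative $\mathsf L=B-\nabla a=in\Omega-r\Omega'e_\vartheta\otimes e_r$ preserves $\mathsf H_n^0$. Its second term is nilpotent. Hence $\|(\zeta+\mathsf L)^{-1}\|\le(\re\zeta)^{-1}+C(\re\zeta)^{-2}$ for $\re\zeta>0$, uniformly in $n$. A matrix computation gives $N=(\mathsf L+2\nabla a)\mathsf L$. With $\mathsf K=\PP_0\nabla a$, we therefore have on $\mathsf H_n^0$
\[
\mathsf A=\big(I+\mathsf K(\sigma_++\mathsf L)^{-1}+\mathsf K(\sigma_-+\mathsf L)^{-1}\big)(\sigma_++\mathsf L)(\sigma_-+\mathsf L).
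\]
For a suitable $\lambda_*$, the inverse $\mathsf A^{-1}$ is thus bounded uniformly in $n$ when $\re\sigma_\pm\ge\lambda_*/2$.

On $\mathsf H_n^0$ we have $(r\xi_r)'=-in\xi_\vartheta$, so the map $\xi\mapsto\xi_r|_{[1,2]}$ is compact. It is zero if $n=0$. Every term of $\langle\mathsf K\xi,\tilde\xi\rangle$ contains $\xi_r$ or $\tilde\xi_r$. Hence $\mathsf K$ is compact, and $\mathsf K=0$ if $n=0$. For $\re\sigma_\pm>0$, it follows that $\mathsf A$ is invertible unless it has a kernel.

The equation $\mathsf A\xi=0$ says that $\xi_1=0$ and that $F=\sigma_+\sigma_-(\xi+\mathsf v\xi)$ is a gradient. With $c=\Omega(\sigma_++\sigma_-+2in\Omega)$,
\[
F_r=(w+r(\Omega^2)')\xi_r-c\,\xi_\vartheta,\qquad F_\vartheta=w\xi_\vartheta+c\,\xi_r .
\]
After eliminating $\xi_\vartheta$, the condition $(rF_\vartheta)'=inF_r$ becomes \eqref{ode} for $y=\xi_r$. So $\mathsf A$ is invertible exactly when $\mathsf d_n\ne0$. In particular $\lambda_n\le\lambda_*/2$.

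Finally, $P=\PP_0B$ is skew-adjoint on $\mathsf H_n^0$, and $\mathsf A=(\sigma_++P)(\sigma_-+P)+O(\langle n\rangle^2)$. Let $\mathsf D=\{|\zeta|<R,\ \re\zeta<\kappa\}$, with $R=C(\kappa)\langle n\rangle^2$ large. Suppose that $\sigma_\pm\notin\mathsf D$. Then either both real parts are at least $\kappa$, or one modulus is at least $R$ and a Neumann series inverts $\mathsf A$. We may therefore move both contours in \eqref{M} to $\partial\mathsf D$, which gives the two bounds.
\end{proof}

Let $\phi_*=\nabla(r^{-m}e^{im\vartheta})$. If $f\in\mathsf H_m$ is supported in $\{1\le r\le2\}$, then $\PP_0f$ is a multiple of $\phi_*$ for $r>2$, and a multiple of $\nabla(r^me^{im\vartheta})$ for $r<1$. We define the \emph{gain} $g(U)$ by
\begin{equation}\label{gain}
-\PP_0\int_0^{U_+}\!\!\int_0^{U_-}\cM_m(U')\phi_*\,dU'=g(U)\phi_*\qquad\text{for }r>2 .
\end{equation}
Here $\cM_m$, like $\mathsf S$, only uses the values of its argument on $\{1<r<2\}$.

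\begin{lemma}\label{amp}
There are $\Omega$, $m\ge100$ and $\lambda>0$ such that $\lambda_n\le\lambda$ for all $n\in m\mathbb Z$, and $|g(U)|\ge2e^{0.99\lambda|U|}$ along a sequence with $|U|\to\infty$.
\end{lemma}
\begin{proof}
First take $\Omega=1_{[1,2]}$, $n=100$ and $\sigma_+=\sigma_-=\zeta$, and put $\varrho=(1+in/\zeta)^2$. Matching $y$ and $wy'$ at $r=1$ and $r=2$ gives
\[
4n^2\varrho\,\mathsf d_n=\big((n-1)\varrho+n+1\big)\big((n+1)\varrho+n-1\big)-4^{-n}(n^2-1)(1-\varrho)^2 .
\]
The right side is positive at $\varrho=0$ and negative at $\varrho=-1$. It therefore has a root $\varrho=-\kappa^2$ with $\kappa>0$, and $\mathsf d_n$ vanishes at $\zeta=n(\kappa-i)/(1+\kappa^2)$.

Now approximate $1_{[1,2]}$, boundedly and almost everywhere, by functions in $C_c^\infty((1,2))$. The first order system for $(y,r^3wy')$ shows that $\mathsf d_n$ converges locally uniformly. By Hurwitz's theorem, we can fix a smooth $\Omega$ with $\lambda_{100}>0$. Let $\lambda=\sup_{k\ge1}\lambda_{100k}$, and choose a positive multiple $m$ of $100$ with $\lambda_m>0.99\lambda$.

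For large $\re\sigma_\pm$, let $\xi=\phi_*-\PP_0\mathsf S\phi_*$, and write $\xi=\mathsf t(\sigma)\phi_*$ for $r>2$. Since $\mathsf v\xi=\mathsf S\phi_*$, the field $\xi+\mathsf v\xi$ is a gradient. Hence $\xi_r$ solves \eqref{ode}. Comparing the coefficients of $r^{-m-1}$ for $r<1$ gives $\mathsf t\,\mathsf d_m=1$.

By \eqref{M} and \eqref{gain}, the Laplace transform $\hat g$ satisfies
\[
\mathsf t(\sigma)=\sigma_+\sigma_-\hat g(\sigma)+\mathsf t(\sigma_+,\infty)+\mathsf t(\infty,\sigma_-)-1 .
\]
The middle two terms are holomorphic for $\re\sigma_\pm>0$, because $\mathsf S(\zeta,\infty)=B(\zeta+\PP_0B)^{-1}$. If the lower bound for $g$ failed, $\mathsf t$ would extend holomorphically to $\{\re\sigma_\pm>0.99\lambda\}$. But $\mathsf d_m$ has a zero in this set, which contradicts $\mathsf t\,\mathsf d_m=1$.
\end{proof}

We fix these $\Omega,m,\lambda$. We then take a point $(A_+,A_-)$ of the sequence in Lemma \ref{amp}, with $A=A_++A_-$ large, and choose $\alpha$ and $\Lambda$ so that
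\begin{equation}\label{par}
\frac12\int_{\pm z>0}\alpha(z)\,dz=A_\pm,\qquad \mu:=\Lambda^{-m-2}g(A_+,A_-)\ \text{ satisfies }\ |\mu|=2 .
\end{equation}
In particular, $e^{\lambda A}\le\Lambda^{1.04m}$, and $\Lambda^\delta>4$ if $A$ is large.

\subsection{The estimates for one tube}
Fix a mode $n$. We transport $B$, $N$ and $\cM_n$ to $T_j$ by dilation in $x'$. On mode $n$ fields on $\R^+\times T_j$, set
\[
\Pi=1_{T_j}\PP1_{T_j},\quad \Pi_0=1_{T_j}\PP_01_{T_j},\quad \cJ_\pm=\alpha_j^\pm\partial_\pm^{-1},\quad
\mathcal V=B(\cJ_++\cJ_-)+N\cJ_+\cJ_- .
\]
The operators $\cJ_\pm$ commute with each other and with $B,N,\Pi_0$. Moreover,
\begin{equation}\label{V}
\mathcal V\,\Box\xi=(D_+D_--\Box)\xi+\alpha_j^+\alpha_j^-\nabla^2\Psi_j\,\xi
\end{equation}
if $\xi$ has zero initial data. As in \eqref{loc}, the $L^2$ norms of $\Pi f$ on cells are bounded by $Ck_{\ell_j}$ convolved with those of $f$. By Lemma \ref{ghost}, the series
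\[
\cS_j=(I+\mathcal V\Pi)^{-1}\mathcal V=\sum_{k\ge0}(-\mathcal V\Pi)^k\mathcal V
\]
converges in the operator norm of $|\cdot|_{\ell_j}$, uniformly for large $j$. Its main part is
\begin{equation}\label{B}
\cB_j\phi(t,x_1)=\frac12\alpha_j^+\alpha_j^-\iint_{|x_1-y_1|<t-t',\ t'>0}\cM_n(U)\phi(t',y_1)\,dy_1\,dt',
\end{equation}
where $U_+=\frac12\int_{y_1+t'}^{x_1+t}\alpha_j$ and $U_-=\frac12\int_{x_1-t}^{y_1-t'}\alpha_j$. These two intervals are disjoint, so $|U|\le A$.

\begin{lemma}\label{tube}
For fixed $n$ and $\eta>0$, in the operator norm of $|\cdot|^*_{\ell_j}$,
\[
\|\cB_j\|\le CA^2\sup_{|U|\le A}\|\cM_n(U)\|+o(1),\qquad
\|\cS_j-\cB_j\|\le C(\eta)\langle n\rangle^CAe^{\eta A}+o(1).
\]
\end{lemma}
\begin{proof}
Write $\ell=\ell_j$ and $\tau=\tau_j$. The commutators $[\partial_1,\cS_j]$ and $[\partial_1,\cB_j]$ only differentiate $\alpha_j$, so they have norm $\lesssim1/\tau$ for $|\cdot|_\ell$. Since $\ell^\delta/\tau=o(1)$, it suffices to use the norm $|\cdot|_\ell$. The first bound then follows from \eqref{B} and Cauchy--Schwarz on cells.

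For the second bound, we claim that
\begin{equation}\label{small}
\|[\Pi,\cJ_\pm]\|+\|(\Pi-\Pi_0)\cJ_+\cJ_-\|\lesssim\ell/\tau .
\end{equation}
We have $[\Pi,\cJ_\pm]=[\Pi,\alpha_j^\pm]\partial_\pm^{-1}$. Between cells at distance $z$, the commutator has norm at most $C\langle z/\ell\rangle^{-3}$ times the oscillation of $\alpha_j^\pm$ on their union. The integral of this oscillation along a characteristic of $\partial_\pm$ is $\lesssim(\ell+|z|)/\tau$. This bounds the first term of \eqref{small}.

Next, $\Pi=\Pi_0$ on fields independent of $x_1$. To estimate $(\Pi-\Pi_0)f$ on a cell, we may therefore subtract the $x_1$-average of $f$ over that cell. Poincar\'e's inequality and the kernel bound give $|(\Pi-\Pi_0)f|_\ell\le C\ell|\partial_1f|_\ell$. Also $\|\partial_1\cJ_+\cJ_-\|\lesssim1/\tau$, because $\cJ_+\cJ_-=\alpha_j^+\alpha_j^-\Box^{-1}$ and $2\partial_1\Box^{-1}=\partial_-^{-1}-\partial_+^{-1}$. This proves \eqref{small}.

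Along characteristics, $\cJ_\pm^k$ has kernel $\alpha_j^\pm U_\pm^{k-1}/(k-1)!$. Hence its norm is at most $2A^k/(k-1)!$ for large $j$. We may thus apply \eqref{small} term by term to the series for $\cS_j$, and obtain
\[
\cS_j=\sum_{k,l\ge1}c_{kl}(\Pi_0)\cJ_+^k\cJ_-^l+\sum_\pm\sum_{k\ge1}B(-\Pi B)^{k-1}\cJ_\pm^k+o(1).
\]
The first sum is $\cB_j$. Each of the other two equals
\begin{equation}\label{pure}
\frac1{2\pi i}\oint B(\zeta+\Pi B)^{-1}\sum_{k\ge1}\zeta^{k-1}\cJ_\pm^k\,d\zeta .
\end{equation}
On $L^2(T_j)$, the resolvent is the restriction of $\zeta^{-1}\big(I-(\zeta+\PP B\PP)^{-1}\PP B\big)$, and $\PP B\PP$ is skew-adjoint. So its norm is at most $C(\eta)\langle n\rangle$ at distance at least $\eta$ from the segment $i[-\|B\|,\|B\|]$.

By Schur's test, $[x_1/\ell,\Pi]$ is bounded on $L^2(T_j)$. Hence the resolvent is also bounded for the norm $\|\langle(x_1-z)/\ell\rangle f\|_{L^2}$, by $C(\eta)\langle n\rangle^C$, uniformly in $z$. Apply this to a field supported in one cell, use Cauchy--Schwarz, and sum over cells. This gives the same bound for $|\cdot|_\ell$. Finally, take the contour in \eqref{pure} at distance $\eta$ from the segment. The series in \eqref{pure} has kernel $\alpha_j^\pm e^{\zeta U_\pm}$, and so has norm at most $2Ae^{\eta A}$.
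\end{proof}

\subsection{Proof of Proposition \ref{lin}}
\textbf{Step 1: reduction to the interaction of different tubes.}
Let $\mathcal Y'\subset\mathcal Y$ consist of the sums $\sum_jh_j$ with $\supp h_j\subset\supp\Omega_j$. Its norm is equivalent to $\sup_j\|h_j\|_{\ell_j}$. The operator $E\cH$ maps $\mathcal Y$ into $\mathcal Y'$. By (U2), it suffices to study $\mathcal L$ on $\mathcal Y'$.

Let $\mathcal Z$ be the space of sequences $(\phi_j)$ of $m$-symmetric divergence-free fields on $\R^+\times T_j$, with norm $\sup_j\|\nabla\phi_j\|_{\ell_j}$. We identify fields that differ by $c(t)e_1$; these are annihilated by $E_j$. Define $\cH'\colon\mathcal Y'\to\mathcal Z$ by $(\cH'h)_j=\sum_{i\ne j}\cH h_i|_{T_j}$.

By \eqref{loc}, \eqref{Ej} and Lemma \ref{ghost}, $I-E_j\cH$ has an inverse of norm $\lesssim1$ on pairs supported in $\supp\Omega_j$. Put $\mathcal T=\big((I-E_j\cH)^{-1}E_j\big)_j\colon\mathcal Z\to\mathcal Y'$. On $\mathcal Y'$,
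\[
\mathcal L=\operatorname{diag}(I-E_j\cH)\,(I-\mathcal T\cH').
\]
By (U2) again, it suffices to show that $I-\cK$ is underdetermined on $\mathcal Z$, uniformly in $j_0$, where $\cK=\cH'\mathcal T$. The operator $\cK$ preserves modes, and the projection onto each mode has norm one. We write $\cK_n$ for the restriction of $\cK$ to mode $n$.

\textbf{Step 2: a formula for $\cK_n$.}
Let $\phi$ be divergence-free of mode $n$ on $T_j$, and let $h=\mathcal T_j\phi$. Then $h=E_j(\phi+\cH h)$. Put $\xi=(D_+D_-)^{-1}(\phi+\cH h)$ on $T_j$, and $f=\mathcal V\Box\xi$. The scalar component of the equation for $h$ gives $D_+D_-\dv\xi=0$, so $\dv\xi=0$.

The field $u=\cH h-(D_+D_--\Box)\xi$ equals $\Box\xi-\phi$ on $T_j$, and equals $\cH h$ outside $\supp\Omega_j$. Hence it is divergence-free on $\R^3$. The vector component of the equation and \eqref{V} give $\curl u=-\curl f$. So $u=-\PP f$. Consequently $f=\mathcal V(\phi-\Pi f)$, that is, $f=\cS_j\phi$. We conclude that
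\[
\cK_n=\cC\cS,\qquad \cS=(\cS_j)_j,\qquad (\cC f)_j=-\sum_{i\ne j}\PP f_i\big|_{T_j}.
\]
We measure $f=(f_j)$ by $\sup_j|f_j|^*_{\ell_j}$. After subtracting averages on circles, $|\phi_j|^*_{\ell_j}\le C\|\nabla\phi_j\|_{\ell_j}$. These averages vanish for $n\ne0$. For $n=0$, they are parallel to $e_1$ and are annihilated by $\mathcal V$. So Lemma \ref{tube} applies to inputs in $\mathcal Z$. Lemma \ref{far} gives
\begin{equation}\label{C}
\|\cC\|\le C\Lambda^{-\delta}+o(1)\quad(n=0),\qquad \|\cC\|+\|\cH'\|\le(C/\Lambda)^{|n|-3}\quad(|n|\ge m).
\end{equation}

\textbf{Step 3: the modes $n\ne\pm m$.}
Fix $\eta=\lambda\delta/(5m)$ and $n_1=3m\lambda_*/\lambda$. Recall that $e^{\lambda A}\le\Lambda^{1.04m}$. We use Lemma \ref{pl} with $\kappa=\eta$ for $n=0$, and with $\kappa=1.01\lambda$ otherwise. If first $A$ and then $j_0$ are large, Lemma \ref{tube} gives
\begin{equation}\label{S}
\|\cS\|\le\Lambda^{\delta/2}\quad(n=0),\qquad \|\cS-\cB\|\le\Lambda^{\delta/2},\quad\|\cB\|\le\Lambda^{1.1m}\quad(m\le|n|\le n_1).
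\end{equation}
For any fixed $n_2$, once $j_0$ is large, the two lemmas also give $\|\cS\|\le C|n|^CA^2\Lambda^{n_1/2}$ for $n_1<|n|\le n_2$. By \eqref{C},
\[
\sum_{|n|\le n_2,\ n\ne\pm m}\|\cK_n\|\le\frac18
\]
if $A$ is large. The required size of $A$ does not depend on $n_2$.

For the remaining modes, $\|\cK_n\|\le\|\mathcal T\|(C/\Lambda)^{|n|-3}$, and $\|\mathcal T\|$ is bounded independently of $n$ and $j_0$. We choose $n_2$ after $A$ and before $j_0$. Then $\|\cK\|\le\frac14$ on the complement of the modes $\pm m$.

\textbf{Step 4: the mode $m$.}
Let $\mathcal W$ be the space of sequences $f=(f_j)$ of mode $m$ fields on $\R^+\times T_j$, supported in $\{\tau_j\le|x_1|+t\le2\tau_j\}$. By \eqref{B}, $\cB$ takes values in $\mathcal W$, and $\cB_j\phi$ depends only on $\phi$ in $\{|x_1|+t\le2\tau_j\}$. We examine the entries $-\cB_j\PP f_i$ of $\cB\cC$ on $\mathcal W$.

\emph{Case 1: $i<j$.} At each time, the support of $f_i$ is at distance at least $\tau_i/2$ from $\{|x_1|+t\le2\tau_j\}$. Also, $\PP f_i$ vanishes on the axis. The kernel bound for $\nabla\PP f_i$ shows that this entry has norm $\lesssim(\ell_i/\tau_i)^2$. The sum over $i$ is $o(1)$.

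\emph{Case 2: $i\ge j+2$.} By Lemma \ref{far}(3) and \eqref{S}, these entries have total norm at most $C\Lambda^{1.1m-2(m-3)}\le C\Lambda^{-0.84m}$.

\emph{Case 3: $i=j+1$.} Define a functional $\langle f\rangle_j$, bounded by $C|f|_{\ell_j}$, through
\[
\PP_0\iint f\,dx_1\,dt=\langle f\rangle_j\,\phi_{*,j}\quad\text{for }r>2\ell_j,\qquad \phi_{*,j}=\ell_j\phi_*(x'/\ell_j).
\]
Integration in $x_1$ turns $\PP$ into $\PP_0$, and $\phi_{*,j+1}=\Lambda^{-m-2}\phi_{*,j}$. Hence, on $T_j$,
\[
\iint\PP f_{j+1}\,dx_1\,dt=\Lambda^{-m-2}\langle f_{j+1}\rangle_{j+1}\,\phi_{*,j}.
\]
The part of $\PP f_{j+1}$ outside $\{|x_1|+t<\tau_j\}$ has $|\cdot|_{\ell_j}$ norm $o(1)\|f\|$. It can be neglected, since $\|\partial_1\cJ_+\cJ_-\|\lesssim1/\tau_j$ implies $|\cB_j\phi|^*_{\ell_j}\lesssim|\phi|_{\ell_j}$.

Now consider source points $(t',y_1)$ with $|y_1|+t'<\tau_j$. Since $\alpha_j=0$ on $[-\tau_j,\tau_j]$, the kernel in \eqref{B} does not depend on the source point. Therefore
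\[
-\cB_j\PP f_{j+1}=\langle f_{j+1}\rangle_{j+1}\,\mathsf e_j+o(1)\|f\|,
\]
where
\[
\mathsf e_j=-\tfrac12\Lambda^{-m-2}\alpha_j^+\alpha_j^-1_{|x_1|<t}\,\cM_m\Big(\tfrac12\int_0^{x_1+t}\!\alpha_j,\ \tfrac12\int_{x_1-t}^0\!\alpha_j\Big)\phi_{*,j}.
\]
As in \eqref{S}, $|\mathsf e_j|^*_{\ell_j}\le C\Lambda^{0.1m}$. Since $dU=\frac12\alpha_j^+\alpha_j^-\,dx_1\,dt$, \eqref{gain} and \eqref{par} give $\langle\mathsf e_j\rangle_j=\mu$.

It remains to solve the model system
\[
f_j-\langle f_{j+1}\rangle_{j+1}\,\mathsf e_j=\tilde f_j,\qquad j\ge j_0 .
\]
For $c_j=\langle f_j\rangle_j$, it reduces to $c_j-\mu c_{j+1}=\langle\tilde f_j\rangle_j$. Because $|\mu|=2$, the solution with $c_{j_0}=0$ satisfies $\sup|c_j|\le\sup|\langle\tilde f_j\rangle_j|$. Moreover, $c_j=\mu^{-j}$ is a bounded nonzero solution of the homogeneous system. The model operator is thus $C\Lambda^{0.1m}$-underdetermined.

By (U1) and Cases 1--3, $I-\cB\cC$ is $C\Lambda^{0.1m}$-underdetermined on $\mathcal W$. By (U2), \eqref{C} and \eqref{S}, $I-\cC\cB$ is $C\Lambda^{0.23m}$-underdetermined. Finally,
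\[
\|\cK_m-\cC\cB\|\le C\Lambda^{-0.97m+\delta/2},
\]
so (U1) applies to $I-\cK_m$ when $A$ is large. The mode $-m$ follows by conjugation. Together with Step 3, this proves part (1).

\textbf{Step 5: positive initial times.}
For every operator used in Steps 1--3, the output up to a given time depends only on the input up to that time. The map $S\mapsto1_{\mathcal I}S1_{\mathcal I}$ therefore respects products and does not increase norms.

Fix $t_0>0$. If $2\tau_j<t_0$, then $1_{\mathcal I}\cB_j=0$. For the finitely many other $j$, \eqref{B} shows that $\|1_{\mathcal I}\cB_j1_{\mathcal I}\|\to0$ as $t_1\downarrow t_0$. Hence $\|1_{\mathcal I}\cK1_{\mathcal I}\|\le\frac12$ for a suitable $t_1$. The identities of Step 1 now show that $1_{\mathcal I}\mathcal L1_{\mathcal I}$ is invertible on functions supported in $\mathcal I$, with a bound independent of $t_0$ and $j_0$. This proves part (2). \qed

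\end{document}
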